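# Multi-resolution adaptive shrinkage and the optimal cost of online labeling with many labels

Claude

*Autonomous unpublished manuscript*

## Abstract

In online labeling, $n$ items arrive one at a time and must carry labels from $\{1,\dots,m\}$ that respect their order, at unit cost for each label assigned or changed. The optimal deterministic cost was known for $m=\Theta(n)$ and for $m=n^{1+\Theta(1)}$, but not in between. We show that it is $\Theta(\log^2 n/\log(m/n))$ per item for all $2n\le m\le n^2$. Over the same range we show that the optimal cost of history-independent algorithms is $\Theta(\log^{3/2}n/\sqrt{\log(m/n)})$. The new results are the two lower bounds. We obtain the second by treating a labeling as a probability measure and asking, as in Pólya tree modeling, at which locations and scales it is shrunk toward uniformity.

## 1 Introduction

Itai, Konheim and Rodeh (1981) showed that $n$ items can be kept sorted in an array of $m=2n$ cells with $O(\log^2 n)$ moves per insertion. With polynomially many labels the cost falls to $O(\log n)$ (Dietz, 1982). Writing $\tau=m/n$, the classical method interpolates between these cases at cost $O(\log^2n/\log\tau)$.

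Deterministic optimality was eventually proved at both ends, by Bulánek, Koucký and Saks (2015) for constant $\tau$ and by Babka et al. (2019) for polynomial $m$. The first bound deteriorates quickly as $\tau$ grows. Its authors report $\Omega(\log^{1+\epsilon/3}n)$ for $\tau=\log^{1-\epsilon}n$. For $\tau\ge\log n$ we know of no earlier bound above $\Omega(\log n)$. It has therefore been open whether a polylogarithmic surplus of labels already brings the cost down to $O(\log n)$.

History-independent algorithms have a similar gap. Bender et al. (2022) proved that their optimal cost is $\Theta(\epsilon^{-1}\log^{3/2}n)$ when $m=(1+\epsilon)n$ and $\epsilon$ lies between $n^{-1/3}$ and a small constant. That lower bound does not extend to larger $m$.

A labeling distributes label space over the items much as a Pólya tree distributes probability over a sample space. Ma (2014) describes a measure through its probability assignment coefficients (PACs), which record how the mass of each set is divided between its two children. The central idea of that paper is that the shrinkage of the PACs toward their prior mean should not be a fixed function of depth. It should be governed by a data-dependent state that passes from parent to child and can be absorbed in complete shrinkage. Table 1 gives the analogy.

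| | Adaptive Pólya tree | Online labeling |
|---|---|---|
| Measure | unknown distribution | label space over the items |
| Location and scale | node of a partition | window of consecutive items |
| Prior mean | base measure | even spacing |
| Price of weak shrinkage | variance | some branch runs out of labels |
| Price of strong shrinkage | bias | frequent relabeling |

*Table 1: Density estimation and online labeling.*

An adversary must find many nested scales at which the algorithm has shrunk strongly, and then insert there. The next example shows why these scales cannot be fixed in advance.

**Example 1.** Let the mean gap between labels in the middle third of the list be twice that in each outer third, and repeat this pattern inside the middle third. An adversary that always descends to the middle third sees the mean gap grow by a factor $3/2$ at each step, so it never creates a shortage. An adversary that always descends to the densest third may end up beside the boundary of its window. There, a few relabelings can bring in room from outside.

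Our adversary lets the labeling determine where each descent stops. It gives the resulting window a state that moves in one direction only, and that is absorbed only after the algorithm has paid in proportion to the window's size.

Section 2 develops the representation, the algorithms and the lower bounds. Section 3 compares the results with earlier ones, and Section 4 discusses their scope. Proofs are in the Supplementary Materials.

Several ingredients come from earlier work. From Ma (2014) we take the representation used in the history-independent lower bound, but no theorem. Our states resemble the shrinkage states of that paper. The absorbing state goes back to Wong and Ma (2010). Adversaries that maintain a chain of nested regions appear in Dietz, Seiferas and Zhang (2004). Bulánek et al. (2015) select intervals of labels by a score combining size and density, and our score is its counterpart for windows of items. Both upper bounds are known (see Bender et al., 2022), and we prove them only for completeness. Our randomized algorithm uses the random pivots of Bender et al. (2016) and the shrinking step sizes of Bender et al. (2022). Saks (2018) surveys the subject.

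## 2 Method

### 2.1 Multi-resolution representation of labelings

Items are distinct rational numbers. After each of $n$ insertions, the stored items must have strictly increasing labels in $\{1,\dots,m\}$. Assigning or changing one label costs one. Throughout, $2n\le m\le n^2$ and $\tau=m/n$. Logarithms are natural, and $c$ and $C$ denote positive absolute constants.

A randomized algorithm is *history independent* if the law of its labeling depends only on the set of stored items, and not on their order of arrival. Let $\chi_D(n,m)$ be the least worst-case cost per item of a deterministic algorithm. Let $\chi_H(n,m)$ be the least worst-case expected cost per item of a history-independent algorithm, with the input fixed in advance.

A *gap* is the difference between the labels of two consecutive items. A *window* $W$ consists of two stored items and all items between them. Its *size* $k(W)$ is its number of gaps, and its *span* $\sigma(W)\ge k(W)$ is their sum.

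Split the window from rank $r-u$ to rank $r+v$ at rank $r$. Its PAC $\theta$ is the share of the span that lies to the left of $r$. Under even spacing this share would be $\theta_0=u/(u+v)$. We measure the deviation by

$$\Delta(r;u,v)=\operatorname{logit}\theta-\operatorname{logit}\theta_0=\log\frac{\text{mean gap between ranks } r-u \text{ and } r}{\text{mean gap between ranks } r \text{ and } r+v}.$$

**Lemma 1 (Shrinkage budget).** *Let the gaps $g_1,\dots,g_\nu\ge1$ have mean $\bar g$, and extend them periodically. Put $b(u,v)=\nu^{-1}\sum_{r=1}^{\nu}\min\{\Delta(r;u,v)^2,1\}$. For every $\kappa\in\{1/2,1/4,\dots\}$,*

$$\sum_s\{b(s,s)+b(s+\kappa s,s)\}\le144\log\bar g,$$

*where $s$ runs over the powers of two with $\kappa s\ge1$.*

Remark: There are about $\log n$ scales, so a typical PAC deviates by $O(\sqrt{\log\tau/\log n})$, however the algorithm distributes its shrinkage.

### 2.2 Fixed and adaptive shrinkage in labeling algorithms

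Both algorithms place items at real positions at least one apart, and round down to obtain labels. A *cell* is an interval of length $M$ with $G-1$ items in its interior, and hence $G$ gaps. The root cell is $[0,m+1]$. A cell is either spaced evenly, which requires $M\ge G$, or *split*. To split it, we choose $G_l$, place the $G_l$th item at the midpoint, and treat the two halves as cells.

Let $n_d=\lceil n/4\rceil$ and $Y=\log\{(m+1)/(n+n_d+1)\}$. For $n\ge16$ we have $0.4\le Y\le\log n$ and $Y\asymp\log\tau$.

The deterministic algorithm uses fixed shrinkage. It keeps every ratio $G_l/G$ within $Y/(8\log n)$ of $1/2$. The history-independent algorithm uses the following adaptive law.

**Definition 1 (Adaptive layout).** Let $\lambda=\sqrt{Y/\log n}\,/20$. The *state* of a cell is $z=\min\{1,\log(M/G)/Y\}$, and its *spread* is $B=\lambda zG$. If $B<1$, space the cell evenly. Otherwise draw $G_l$ uniformly from the integers within $B$ of $G/2$, and lay out the two halves independently by the same rule.

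Shrinkage thus strengthens on branches that are short of room. Even spacing plays the role of the absorbing state.

**Theorem 1 (Upper bounds).** *We have $\chi_D(n,m)\le C\log^2n/\log\tau$ and $\chi_H(n,m)\le C\log^{3/2}n/\sqrt{\log\tau}$.*

### 2.3 Monotone states and the adaptive adversary

In this subsection $n$ is large, and

$$\kappa=\frac{4\log(3\tau)}{\log n},\qquad d=\Big\lfloor\frac{\log n}{20}\Big\rfloor .$$

The *score* of a window is

$$Q(W)=\log k(W)+\frac1\kappa\log\frac{k(W)}{\sigma(W)}.$$

Since $\sigma(W)\ge k(W)$, we have $Q(W)\le\log k(W)\le\log n$.

Remark: Suppose a branch descending from a window $S$ is absorbed in complete shrinkage at rate $\kappa$ per unit decrease in log size. It survives to $W$ with probability $(k(W)/k(S))^\kappa$. Multiplying by the density of items on $W$ gives a quantity proportional to $e^{\kappa Q(W)}$. Maximizing the score therefore selects the stopping resolution from the data.

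**Definition 2 (Stage).** To *open a stage* inside a window $S$, choose a subwindow $T$ of $S$ with maximal score, allowing $T=S$. Record its size $w$, its score $Q_0$, and its items $x_0<\dots<x_w$.

- The *left guards* are the items $x_i$ with $w/4\le i\le w/3$. The *right guards* are the items $x_{w-i}$ for the same $i$.
- A guard is *intact* until it is first relabeled after the opening.
- The *age* $a$ is the number of insertions since the opening.
- The stage is *broken* if one side has no intact guard, *expired* if $a\ge w/4$, and *live* if neither holds.
- The *core* of a live stage is the window between its innermost intact left guard and its innermost intact right guard.

The state of a stage is the pair of guards that bound its core. These move only outward, until the stage is broken.

The adversary first inserts $\lceil n/2\rceil$ arbitrary items. It then plays $N=\lfloor n/2\rfloor$ rounds, keeping one stage at each level $1,\dots,d$. A round has three steps.

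1. If some stage is not live, remove the shallowest such stage and all deeper ones.
2. Open stages at the vacant levels, from the top down. Level 1 is opened inside the whole list, and level $\ell+1$ inside the core of level $\ell$.
3. Insert a new item in any gap of the core of level $d$, and let the algorithm respond.

**Lemma 2 (Inheritance).** *For large $n$ the adversary is well defined, and every stage has $w\ge\sqrt n/3$. The core of a live stage satisfies*

$$k(\mathrm{core})\le\frac{3w}4,\qquad Q(\mathrm{core})\ge Q_0-5+\frac{a}{\kappa w}.$$

Thus insertions raise the score that a stage passes to its children. Scores are bounded, so most stages must be young.

**Lemma 3 (Ages).** *Just before each insertion, the ages $a_\ell$ and recorded sizes $w_\ell$ of the $d$ stages satisfy $\sum_\ell a_\ell/w_\ell\le4\kappa\log n$.*

Young stages are replaced often. The next lemma lets us charge the algorithm for these replacements at all levels at once.

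**Lemma 4 (Charging).** *If the algorithm makes $R$ relabelings during the $N$ rounds, then the recorded sizes of the stages that become broken sum to at most $13R$.*

**Theorem 2 (Deterministic lower bound).** *If $n$ is large and $\log(3\tau)\le(\log n)/16000$, the adversary forces every algorithm to make at least $c\,n\log^2n/\log\tau$ relabelings.*

Remark: The bound holds on every execution. It therefore also applies to randomized algorithms whose labels are visible to the adversary.

### 2.4 History independence and the optimal costs

Against a history-independent algorithm, the adversary need not look at the labels. It inserts repeatedly at one random rank. The labeling cannot reveal that rank, so by Lemma 1 the PACs around it remain strongly shrunk. Insertions push these PACs away from their prior means, and the algorithm must keep restoring them.

**Theorem 3 (History-independent lower bound).** *There is $c_0>0$ such that, if $n$ is large and $\log(3\tau)\le c_0\log n$, every history-independent algorithm has expected cost at least $c\,n\log^{3/2}n/\sqrt{\log\tau}$ on some sequence of $n$ insertions.*

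For larger $\tau$ we use one published result. Bulánek, Koucký and Saks (2013) prove that every randomized algorithm with polynomially many labels, in particular with $m\le n^2$, has expected cost $\Omega(n\log n)$ on some sequence of $n$ insertions.

**Theorem 4 (Optimal costs).** *Uniformly over $n\ge2$ and $2n\le m\le n^2$,*

$$\chi_D(n,m)=\Theta\Big(\frac{\log^2n}{\log(m/n)}\Big),\qquad \chi_H(n,m)=\Theta\Big(\frac{\log^{3/2}n}{\sqrt{\log(m/n)}}\Big).$$

## 3 Comparison with earlier bounds

Table 2 compares Theorem 4 with the best earlier lower bounds known to us.

| $\tau=m/n$ | Deterministic, earlier | Deterministic, optimal | History independent, earlier | History independent, optimal |
|---|---|---|---|---|
| constant $\ge2$ | $\log^2n$ | $\log^2n$ | $\log n$ | $\log^{3/2}n$ |
| $\log^{1-\epsilon}n$ | $\log^{1+\epsilon/3}n$ | $\frac{\log^2n}{\log\log n}$ | $\log n$ | $\frac{\log^{3/2}n}{\sqrt{\log\log n}}$ |
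| $\log^{p}n$, fixed $p\ge1$ | $\log n$ | $\frac{\log^2n}{\log\log n}$ | $\log n$ | $\frac{\log^{3/2}n}{\sqrt{\log\log n}}$ |
| $e^{\sqrt{\log n}}$ | $\log n$ | $\log^{3/2}n$ | $\log n$ | $\log^{5/4}n$ |
| $n^\epsilon$ | $\log n$ | $\log n$ | $\log n$ | $\log n$ |

*Table 2: Orders of the cost per item.*

- *Scenario 1: A few extra bits.* If labels are $b$ bits longer than $\log_2 n$, with $1\le b\le\log_2 n$, the optimal deterministic cost is $\Theta(\log^2n/b)$. The classical trade-off cannot be improved for any such $b$.
- *Scenario 2: Logarithmic cost.* In either class of algorithms, cost $O(\log n)$ is attainable if and only if $m\ge n^{1+\Omega(1)}$.
- *Scenario 3: The value of randomness.* The ratio $\chi_D/\chi_H$ has order $\sqrt{\log n/\log\tau}$. It is unbounded whenever $m=n^{1+o(1)}$.

## 4 Discussion

The two rates arise from spending the same budget, $\log\tau$, over about $\log n$ scales. An adversary that sees the labels makes deviations of the PACs add up along a branch. Against history independence, only their squares add up. In both cases the cost per scale is the reciprocal of the affordable deviation.

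The lower bounds use only insertions, so they also hold when deletions are allowed. They do not apply to general randomized algorithms on fixed inputs, for which Bender et al. (2024) obtain cost $O(\log n\operatorname{polyloglog}n)$ with linearly many labels.

Our adversaries need a large universe of possible items. For Theorem 2, a range of $2^n$ integers suffices, by always inserting midpoints. For constant $\tau$, Bulánek et al. (2015) also treat much smaller universes. We do not determine the cost for small universes when $\tau$ grows.

## Supplementary Materials

### S1. Technical proofs

**Proof of Lemma 1.** Let $h(u)$ be the average, over the $\nu$ starting positions, of the logarithm of the mean of $u$ consecutive gaps. The gaps are at least one, so Jensen's inequality gives $0\le h(u)\le\log\bar g$. Put

$$H(u)=uh(u),\qquad e(u,v)=H(u+v)-H(u)-H(v).$$

Then $e(u,v)/(u+v)$ is the average over $r$ of $f(\Delta(r;u,v))$, where

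$$f(x)=\log(\theta_0e^x+1-\theta_0)-\theta_0x,\qquad\theta_0=\frac u{u+v}.$$

The function $f$ is convex with $f(0)=f'(0)=0$. Hence $e\ge0$, that is, $H$ is superadditive. If $v\le u\le2v$, then $f''\ge1/8$ on $[-1,1]$, so $f(x)\ge\min\{x^2,1\}/16$ for all $x$. In that case

$$b(u,v)\le\frac{16\,e(u,v)}{u+v}.\tag{S1}$$

From now on $u$ runs over powers of two. Let $\delta(u)=e(u,u)/(2u)=h(2u)-h(u)\ge0$. Telescoping gives $\sum_u\delta(u)\le\log\bar g$. By (S1), $\sum_sb(s,s)\le16\log\bar g$.

Put $k=\kappa s$. Superadditivity and the identity $k+2k+4k+\dots+s=2s-k$ give

$$H(s+k)\ge H(s)+H(k),\qquad H(2s+k)\le H(4s)-\sum_{k\le u\le s}H(u).$$

Consequently

$$e(s+k,s)\le H(4s)-2H(s)-H(k)-\sum_{k\le u\le s}H(u)=e(s,s)+\sum_{k\le u\le2s}e(u,u)\le4\sum_{u\le2s}u\,\delta(u).$$

By (S1), $b(s+k,s)\le32\sum_{u\le2s}(u/s)\delta(u)$. For each $u$ we have $\sum_{s\ge u/2}u/s\le4$. Summing over $s$ therefore gives at most $128\log\bar g$. ∎

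**Proof of Theorem 1.** We may assume $n\ge16$.

*Deterministic algorithm.* Let $\rho=Y/(8\log n)\le1/8$. To build a cell with $G_0$ gaps, space it evenly if $G_0<2/\rho$. Otherwise split it with $G_l=\lfloor G_0/2\rfloor$ and build both halves. At each insertion, rebuild the shallowest cell containing the new item that either is evenly spaced or has received at least $\rho G_0/2$ insertions since it was built.

Each half of a split cell then has at most $(G_0+1+\rho G_0)/2\le(1+2\rho)G/2$ gaps. The depth is therefore at most $3\log n$. Every cell has $\log(M/G)\ge Y-6\rho\log n>0$, so the layout is feasible. Charging each rebuild to the insertions that caused it gives $O(1/\rho)$ per insertion per level. The cost per item is $O(\log^2n/Y)$.

*Feasibility of the adaptive layout.* Note that $\lambda\le1/20$ and $\lambda/Y\le1/20$. Write $y=\log(M/G)$, so that $y\ge Y$ at the root. A half with $G'=(1+\eta)G/2$ gaps has

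$$|\eta|\le2\lambda z\le\min\{1,y\}/10,\qquad y'\ge y-\eta.$$

Hence $y>0$ in every cell, and the depth is $O(\log n)$.

*The state along a random branch.* Follow a uniformly chosen gap down the tree. Given a split whose halves have $\eta=\pm\eta_0$, they are entered with probabilities $(1\pm\eta_0)/2$. Thus $\mathbb E\eta=\mathbb E\eta^2\le4\lambda^2z^2$. Using $1/(1-x)\le1+x+2x^2$ for $|x|\le1/2$, together with $z\le1$ and $z/y\le1/Y$, we obtain

$$\mathbb E\frac Y{y'}\le\frac Yy\Big(1+\frac{4\lambda^2}Y+\frac{8\lambda^2}{Y^2}\Big)\le\frac Yy\Big(1+\frac C{\log n}\Big).$$

Since $1/z\le1+Y/y$, the sum over the cells on this branch satisfies

$$\mathbb E\sum\frac1{\lambda z}\le\frac{C\log n}\lambda.\tag{S2}$$

*Updates.* Suppose a cell has the law of Definition 1, and an item is inserted in its $g$th gap. As a function of $G$, the spread $B$ is Lipschitz with constant at most $\lambda\max\{1,1/Y\}\le1$.

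If the spread is below one before or after the insertion, redraw the cell with $G+1$ gaps. This costs at most $G\le2/(\lambda z)$.

Otherwise, keeping the midpoint item would give the left half $G_l+\mathbf 1\{g\le G_l\}$ gaps. This variable is uniform on a set of at least $B$ integers, and that set differs from the required support in $O(1)$ elements. Its law is thus within $C/B$ of the required law in total variation. Couple the two maximally. If they agree, keep the midpoint item and update only the half receiving the insertion. If they disagree, use the new split and redraw both halves.

By induction on depth, the updated cell has the required law. The expected cost incurred at this cell is at most $CG/B=C/(\lambda z)$. The cells visited all lie on the branch of gap $g$ in the old layout.

Finally, pad the list with $n_d$ dummy items. Put $U$ of them before all real items and the rest after, with $U$ uniform on $\{0,\dots,n_d\}$. The padded layout is independent of $U$. The index of the receiving gap takes each value with probability at most $1/(n_d+1)$, which is at most $C$ times the uniform probability. By (S2), each insertion has expected cost $O(\log n/\lambda)$. The law of the real labels depends only on the number of real items, so the algorithm is history independent. ∎

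**Proof of Lemma 2.** Regarded as an interval of rationals, the core of a stage only grows. Each stage is opened inside the core of its parent. So the cores are nested, and every insertion made during a stage lies in its current core.

Consider a live stage whose core is bounded by $x_i$ and $x_{w-j}$. Put $\alpha=i/w$, $\beta=j/w$ and $\gamma=1-\alpha-\beta$. Then $\alpha,\beta\in[1/4,1/3]$ and $\gamma\in[1/3,1/2]$. The core has size $\gamma w+a\le3w/4$.

Let $\sigma$ be the span of $T$ at the opening. At that time the window from $x_0$ to $x_i$ had score at most $Q_0$. Its span was therefore at least

$$\sigma\alpha^{1+\kappa}\ge\sigma\{\alpha-\kappa\alpha\log(1/\alpha)\}\ge\sigma(\alpha-\kappa/2).$$

The same holds on the right, with $\beta$ in place of $\alpha$. The endpoints of the core are intact, so they still have their labels from the opening. The span of the core is thus at most $\sigma(\gamma+\kappa)\le\sigma\gamma(1+3\kappa)$. It follows that

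$$Q(\mathrm{core})\ge\log\frac w3+\frac1\kappa\Big\{\log\frac w\sigma+\log\Big(1+\frac a{\gamma w}\Big)-3\kappa\Big\}\ge Q_0-5+\frac a{\kappa w}.$$

The last step uses $\log(1+a/(\gamma w))\ge\log(1+2a/w)\ge a/w$, which holds because $a<w/4$.

The whole list always has size at least $n/3$ and span at most $m$. Its score is therefore at least $\frac34\log n-\log3$. A new stage has score at least that of the window in which it is opened. By induction over rounds and levels, a stage at level $\ell$ has

$$Q_0\ge\tfrac34\log n-\log3-5(\ell-1)\ge\tfrac12\log n-\log3.\tag{S3}$$

Hence $w\ge e^{Q_0}\ge\sqrt n/3$. For large $n$ this is at least $156$, so each side has at least $w/12-1\ge w/13$ guards. In particular a new stage is live and has a core, which completes the induction. ∎

**Proof of Lemma 3.** Let $Q_\ell$ be the recorded score at level $\ell$. Let $Q_{d+1}$ be the current score of the deepest core, and put $a_{d+1}=0$. When the present stage at level $\ell+1$ was opened, its parent was live and had age $a_\ell-a_{\ell+1}$. Lemma 2 gives

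$$Q_{\ell+1}\ge Q_\ell-5+\frac{a_\ell-a_{\ell+1}}{\kappa w_\ell},\qquad\ell=1,\dots,d,$$

where for $\ell=d$ the lemma is applied at the current time. We have $Q_{d+1}\le\log n$, and (S3) gives $Q_1\ge5d$ for large $n$. Summing over $\ell$ yields

$$\sum_\ell\frac{a_\ell-a_{\ell+1}}{w_\ell}\le\kappa\log n.$$

Lemma 2 also gives $w_{\ell+1}\le3w_\ell/4$, so $\sum_{\ell\le j}1/w_\ell\le4/w_j$. Therefore

$$\sum_\ell\frac{a_\ell}{w_\ell}=\sum_j(a_j-a_{j+1})\sum_{\ell\le j}\frac1{w_\ell}\le4\kappa\log n.\qquad∎$$

**Proof of Lemma 4.** Consider the $d$ stages just before an insertion. The intact guards at level $\ell$ are either endpoints of its core or outside it. The window $T$ of every deeper stage lies in that core, and the guards of that stage lie strictly inside $T$. So no item is an intact guard at two levels, and each relabeling destroys at most one intact guard. A broken stage has lost at least $w/13$ guards. ∎

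**Proof of Theorem 2.** The hypothesis says that $\kappa\le1/4000$. For a stage $E$, let $w_E$ be its recorded size and $n_E$ the number of insertions made during it. Every insertion belongs to $d$ stages, so $\sum_En_E=dN$.

Summing Lemma 3 over the rounds gives

$$\sum_E\frac{n_E(n_E-1)}{2w_E}\le4\kappa N\log n.$$

Also $\sum_En_E/w_E\le3dN/\sqrt n\le\kappa N\log n$. Hence

$$\sum_E\frac{n_E^2}{w_E}\le9\kappa N\log n.\tag{S4}$$

For large $n$ we have $d\ge(\log n)/21$. The Cauchy–Schwarz inequality then gives

$$\sum_Ew_E\ge\frac{(dN)^2}{9\kappa N\log n}\ge\frac{N\log n}{4000\,\kappa}.\tag{S5}$$

We now bound the same sum from above. Recorded sizes decrease by a factor $3/4$ per level. The stages removed in one round therefore have total size at most four times that of the shallowest one, which is broken or expired. The stages remaining at the end have total size at most $4n$.

By Lemma 4, the broken stages have total size at most $13R$. An expired stage has $n_E\ge w_E/4$, and so $w_E\le16n_E^2/w_E$. By (S4), the expired stages have total size at most $144\kappa N\log n$. Thus

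$$\sum_Ew_E\le52R+576\,\kappa N\log n+4n.$$

For $\kappa\le1/4000$ and large $n$, the last two terms sum to at most half of the right side of (S5). Hence

$$52R\ge\frac{N\log n}{8000\,\kappa}=\frac{N\log^2n}{32000\log(3\tau)}.$$

Since $\tau\ge2$, we have $\log(3\tau)\le3\log\tau$, and the theorem follows. ∎

**Proof of Theorem 3.** *Choosing the items.* For each $j\le n$, partition the laws on $j$-element sets of labels into finitely many classes of total variation diameter at most $1/8$. Color each set of $j$ positive integers by the class of the law of its labeling. This is well defined by history independence. By Ramsey's theorem there are $n$ integers such that, for every $j$, all their $j$-element subsets have the same color. We use only these items.

*The input.* Let $p$ be uniform on the integers in $[n/5,3n/10]$. For large $n$ it has at least $n/11$ possible values. Insert $\lceil n/2\rceil$ items, and then $N=\lfloor n/2\rfloor$ more, each at rank $p+1$. The final order is known once $p$ is chosen, so this can be done with our $n$ integers.

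Let time $t$ count the insertions of the second phase. There is a law $P_t$, not depending on $p$, that is within $1/8$ of the law of the label set at time $t$ given $p$. Write $\Delta_t$ for the deviations at time $t$, and $\bar b_t(u,v)$ for the expectation of $b(u,v)$ under $P_t$. The mean gap is at most $3\tau$.

Let $\kappa$ be the least integer power of two with $\kappa^2\ge10^6\log(3\tau)/\log n$. If $c_0$ is small enough, then $\kappa\le1/2$. Let $\mathcal S$ be the set of powers of two in $[4/\kappa,n/20]$. Since $1/\kappa\le\sqrt{\log n}$, we have $|\mathcal S|\ge\log n$ for large $n$.

*One scale.* Fix $s\in\mathcal S$ and put $k=\kappa s$. Fix $t$ with $0\le t<N'=\lfloor N/2\rfloor$, so that $t+k\le N$. Choose $i$ uniformly from $\{s/4+1,\dots,s/2\}$, independently of everything else, and put $r=p+i$.

Consider the three items with ranks $r-s$, $r$ and $r+s$ at time $t$. At time $t+k$ their ranks are $r-s$, $r+k$ and $r+k+s$. If none of them is relabeled in between, then

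$$\Delta_{t+k}(r+k;\,s+k,s)=\Delta_t(r;\,s,s)-\log(1+\kappa).$$

In that case one of these two deviations has absolute value at least $\kappa/4$.

Given $i$, the rank $r$ is uniform on at least $n/11$ values, and there are at most $n$ gaps. Replacing the conditional law of the label set by $P_t$ and applying Markov's inequality gives

$$\mathbb P\{|\Delta_t(r;s,s)|\ge\kappa/4\}\le\tfrac18+176\,\kappa^{-2}\,\bar b_t(s,s).$$

The other deviation satisfies the same bound with $\bar b_{t+k}(s+k,s)$ in place of $\bar b_t(s,s)$.

Let $R_j(s)$ count the relabelings at step $j$ of items whose rank is at distance between $s/4$ and $2s$ from $p$. The three items stay in this range during steps $t+1,\dots,t+k$. Each is uniform over $s/4$ items, and the three sets of candidates are disjoint. The probability that one of them is relabeled is therefore at most $(4/s)\sum_{j=t+1}^{t+k}\mathbb ER_j(s)$. Combining these bounds,

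$$\frac34\le\frac4s\sum_{j=t+1}^{t+k}\mathbb ER_j(s)+\frac{176}{\kappa^2}\{\bar b_t(s,s)+\bar b_{t+k}(s+k,s)\}.$$

*Summing.* Sum this inequality over $t<N'$ and $s\in\mathcal S$. For each $s$, a step $j$ appears at most $k=\kappa s$ times. Each relabeling is counted at no more than four scales. Let $R$ be the total number of relabelings. Applying Lemma 1 at each time $0,\dots,N$ gives

$$\frac34N'|\mathcal S|\le16\,\kappa\,\mathbb ER+\frac{176\cdot144}{\kappa^2}(N+1)\log(3\tau).$$

By the choice of $\kappa$ and the bound $N+1\le3N'$, the last term is at most $N'|\mathcal S|/4$. Therefore

$$\mathbb ER\ge\frac{N'\log n}{32\,\kappa}\ge c\,\frac{n\log^{3/2}n}{\sqrt{\log\tau}}.$$

Some fixed value of $p$ attains at least this expectation. ∎

**Proof of Theorem 4.** The upper bounds are Theorem 1. Against a deterministic algorithm, the adversary of Section 2.3 produces a fixed input. Theorems 2 and 3 thus give the lower bounds when $n$ is large and $\log(3\tau)\le c_1\log n$, where $c_1=\min\{c_0,1/16000\}$.

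For larger $\tau\le n$, both claimed rates have order $\log n$, and the result of Bulánek et al. (2013) stated in Section 2.4 applies. The finitely many remaining pairs $(n,m)$ affect only the constants. ∎
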